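# Tight Lower Complexity Bounds for Semismooth Newton and Interior-Point Methods

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how many Newton systems must be solved to minimize the sum of a quadratic function and a separable prox-regular function. Our bounds apply to every deterministic method that accesses the Hessian through products and through diagonally scaled and shifted linear systems, which are solved exactly. With sign constraints or an $\ell_1$ term, $\Omega(\min\{\sqrt\kappa,\sqrt n\})$ such calls are needed to halve the optimality gap, where $\kappa$ is the condition number. In high dimension, the classical proximal gradient rates, accelerated in the convex cases, are optimal for strongly convex, convex and nonconvex problems. For linear programs accessed through weighted least-squares problems, halving the duality gap takes $\Theta(\sqrt n)$ solves, so the short-step interior-point method is optimal for this task. We also prove that the known exponents for $\ell_p$ regression are optimal for every $p\in[1,\infty]$.

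## 1 Introduction

This paper concerns the global complexity of Newton-type methods for the composite problem
$$\min_{x\in\mathbb R^n}\ F(x):=f(x)+g(x),\qquad f(x):=\tfrac12x^\top Hx+c^\top x,\tag{1.1}$$
under the following conditions.

**Assumption 1.** (i) $H$ is symmetric and $\|H\|_2\le L$.

(ii) $g$ is proper, lsc, separable and prox-regular.

(iii) $\inf F>-\infty$.

Problem (1.1) includes the Lasso, bound-constrained quadratic programs and $\ell_q$-regularized least squares. A lower bound for it holds for every larger class of composite problems. In all our hard instances, $g$ is convex and polyhedral.

### 1.1 Related works

Let $\mathcal P_\gamma g$ be the proximal mapping of $g$, and let
$$\mathcal R_\gamma(x):=\gamma^{-1}\big(x-\mathcal P_\gamma g(x-\gamma\nabla f(x))\big).$$
A regularized semismooth Newton step [20] for $\mathcal R_\gamma(x)=0$ solves
$$\big(WH+\gamma^{-1}(I-W)+\mu I\big)d=-\mathcal R_\gamma(x),\tag{1.2}$$
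where $W$ is a diagonal generalized Jacobian of $\mathcal P_\gamma g$ and $\mu\ge0$. Wu, Wu, Hu, Pan and Yang [25], whose paper is our starting point, alternate steps of this kind with proximal gradient (PG) steps. For prox-regular $g$ they prove global convergence, and superlinear convergence under an error bound and further local conditions. Related methods are analyzed in [3, 11, 12, 22]. In this literature the advantage over PG is local or asymptotic. It leaves open whether some globalization has a better worst-case complexity than first-order methods.

Interior-point methods solve systems of the same form. They halve the duality gap in $O(\sqrt n)$ steps [16, 21, 24], a bound that dates from 1988. Lee and Sidford [13] replaced $n$ by the rank of the constraint matrix, up to logarithms, using leverage scores. For $\ell_p$ regression, the known methods solve $\widetilde O(n^{|p-2|/(2p+|p-2|)})$ weighted least-squares problems [1, 7, 10].

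The lower bounds known to us do not decide whether these counts are optimal. First-order bounds [17, 18, 19] use unconstrained quadratics, which one Newton step solves. Higher-order bounds [4, 6] place the difficulty in an unknown nonquadratic function. The bounds in [2, 8, 23] concern methods that stay in a neighborhood of a central path, and [9] treats one particular line search. We are not aware of an earlier polynomial lower bound for arbitrary methods built from Newton systems.

### 1.2 Main contribution

We let a deterministic method choose the diagonal matrices and the right-hand side of each linear system freely, and we count only the systems solved. All other computation is unrestricted. Our results are as follows.

- For nonnegative quadratic programs and for the Lasso, halving the optimality gap takes $\Omega(\min\{\sqrt\kappa,\sqrt n\})$ systems (Theorem 4.1). Thus the better of accelerated PG and path following is optimal, up to a logarithm.

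- For linear programs with a known central point, halving the duality gap takes $\Theta(\sqrt n)$ systems (Theorem 4.2). For $\ell_p$ regression, a 2-approximation takes $\Omega(n^{|p-2|/(2p+|p-2|)})$ systems (Theorem 4.3).

- In high dimension, no method improves on the linear rate $1-O(1/\sqrt\kappa)$, even under strict complementarity (Theorem 5.1). For nonconvex problems, no method improves on the $O(k^{-1/2})$ residual bound of PG (Theorem 5.2).

The proofs use resisting oracles in the sense of Nemirovsky and Yudin [18]. The main new idea is to keep two contradictory certificates, one primal and one dual, consistent with all answers. Lemma 3.1 shows that both survive one more linear system if each receives a spike of height about $\sqrt n$. There is room for about $\sqrt n$ such spikes.

### 1.3 Notation

We write $[n]=\{1,\dots,n\}$. The Euclidean norm is $\|\cdot\|$, the $i$th unit vector is $\mathbf e_i$, and the vector of ones is $\mathbf 1$. For $S\subset[n]$, let $\mathbf 1_S=\sum_{i\in S}\mathbf e_i$, and let $x_S$ be the restriction of $x$ to $S$. The indicator function of a set $C$ is $\delta_C$, and $F^*=\inf F$.

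## 2 Preliminaries

### 2.1 Newton-type methods

**Definition 2.1.** A query to the *Newton oracle* of $H$ is a triple $(A,B,b)$, where $A,B$ are diagonal matrices and $b\in\mathbb R^n$. The oracle returns a vector $d$ together with $Hd$. If $AH+B$ is nonsingular, $d$ solves
$$(AH+B)d=b.$$
Otherwise $d$ is either a solution or a nonzero null vector, at the oracle's discretion. The query is *monotone* if $A,B\succeq0$ and $A+B\succ0$.

A *Newton-type method with $k$ calls* is a deterministic procedure that knows $n$, $c$, $g$ and bounds on the spectrum of $H$. It makes $k$ adaptive queries and outputs a point $\widehat x\in\mathbb R^n$.

**Remark 2.1.** The query $(0,I,x)$ yields $f(x)$ and $\nabla f(x)$, hence a PG step. System (1.2), a system with a principal submatrix of $H$, and an interior-point system $(H+D)d=b$ with diagonal $D\succeq 0$ each cost one call. For convex $g$ all these queries are monotone. Since $H$ is known on the span of the previous answers, exact minimization of $F$ over that span is free.

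### 2.2 Weighted projections

**Definition 2.2.** A query to the *projection oracle* of a subspace $\mathcal L\subset\mathbb R^n$ is a pair $(D,b)$, where $D$ is diagonal and positive definite. The oracle returns the unique pair $(y,z)$ with
$$y\in\mathcal L,\qquad z\in\mathcal L^\perp,\qquad y+Dz=b.$$

Thus $y$ solves the weighted least-squares problem $\min_{y\in\mathcal L}\|D^{-1/2}(y-b)\|$. Methods using this oracle are again deterministic, adaptive and otherwise unrestricted.

**Lemma 2.1.** *Let $\Pi$ be the orthogonal projector onto $\mathcal L$, and let $H=\Pi+\kappa(I-\Pi)$ with $\kappa\ge1$. A monotone Newton query can be answered with one projection query.*

**Proof.** Write $d=y+z$ with $y\in\mathcal L$ and $z\in\mathcal L^\perp$, so that $Hd=y+\kappa z$. The system becomes $(A+B)y+(\kappa A+B)z=b$. Both diagonal matrices are positive definite, and it remains to multiply by $(A+B)^{-1}$. $\square$

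**Remark 2.2.** The method of [25] uses the symmetrized system
$$\big(\gamma^{-1}Q(I-WQ)+\mu I\big)d=-Q\mathcal R_\gamma(x),\qquad Q=I-\gamma H.$$
Let $H$ be as in Lemma 2.1, let $\gamma<1/\kappa$, and let $0\preceq W\preceq I$. After multiplication by $Q^{-1}$, the coefficients of $y$ and $z$ are the positive diagonal matrices $\gamma^{-1}(I-qW)+(\mu/q)I$, with $q=1-\gamma$ and $q=1-\gamma\kappa$ respectively. So this system also costs one projection query for each value of $\mu$ tried, and the proof of Theorem 4.1 covers it.

### 2.3 Spikes orthogonal to a subspace

The next lemma makes a spike orthogonal to a given subspace by a small correction. Its first step is the maximum-volume argument; see [15].

**Lemma 2.2.** *Let $m,K,r$ be positive integers, let $\mathcal W\subset\mathbb R^n$ be a subspace of dimension at most $m$, and let $J\subset[n]$ satisfy $|J|\ge2mK+r$. There exist $S\subset J$ with $|S|=r$ and a vector $w$ supported in $J\setminus S$ such that*
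$$\mathbf 1_S+w\perp\mathcal W,\qquad\|w\|_\infty\le r/K,\qquad\|w\|^2\le r^2/K.$$

**Proof.** Let $\psi_1,\dots,\psi_n\in\mathbb R^m$ be the rows of a matrix whose columns span $\mathcal W$. We claim that every index set $C$ with $|C|>2m$ has a subset $C'$ of size $2m$ with the following property: for each $j\in C\setminus C'$,
$$\psi_j=\sum_{i\in C'}\lambda_i\psi_i\quad\text{for some }\lambda\text{ with }\|\lambda\|\le1.$$

Work in the span of $\{\psi_i\}_{i\in C}$, which we may assume is nonzero. Choose $C'$ to maximize the determinant of $\Sigma=\sum_{i\in C'}\psi_i\psi_i^\top$. This determinant is positive. Fix $j\in C\setminus C'$, and put
$$\Sigma_+=\Sigma+\psi_j\psi_j^\top,\qquad \ell_i=\psi_i^\top\Sigma_+^{-1}\psi_i\quad(i\in C'\cup\{j\}).$$
These $2m+1$ numbers sum to at most $m$. Since $\det(\Sigma_+-\psi_i\psi_i^\top)=(1-\ell_i)\det\Sigma_+$, the choice of $C'$ makes $\ell_j$ the smallest of them. Hence $\ell_j<1/2$. The coefficients $\lambda_i=\psi_i^\top\Sigma^{-1}\psi_j$ represent $\psi_j$, and
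$$\|\lambda\|^2=\psi_j^\top\Sigma^{-1}\psi_j=\ell_j/(1-\ell_j)\le1.$$
This proves the claim.

Apply the claim $K$ times, starting from $J$ and removing the selected subset each time. This gives disjoint sets $C_1,\dots,C_K$. Let $S$ consist of $r$ remaining indices. For each $l\in[K]$ there is a vector $\lambda^l$ supported in $C_l$ with $\|\lambda^l\|\le r$ and $\mathbf 1_S-\lambda^l\perp\mathcal W$. Take $w=-K^{-1}\sum_l\lambda^l$. $\square$

## 3 A resisting oracle

Let $\mathcal Y$ and $\mathcal Z$ be the spans of the first and second components of the answers to some projection queries. If $\mathcal Y\perp\mathcal Z$, then every subspace with
$$\mathcal Y\subset\mathcal L\subset\mathcal Z^\perp\tag{3.1}$$
produces exactly these answers. A vector $x\perp\mathcal Z$ may therefore still belong to $\mathcal L$, and a vector $s\perp\mathcal Y$ may still belong to $\mathcal L^\perp$. If $x^\top s\ne0$, these two possibilities exclude each other. The following lemma keeps both open for one more query.

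**Lemma 3.1.** *Let $\mathcal Y\perp\mathcal Z$ with $\dim\mathcal Y+\dim\mathcal Z\le n-3$. Let $x\perp\mathcal Z$ and $s\perp\mathcal Y$, and let $(D,b)$ be a projection query. Suppose that*
$$\xi\perp\mathcal Z+D^{-1}\mathcal Y+\operatorname{span}\{D^{-1}b,\,D^{-1}x,\,s\},\tag{3.2}$$
$$\zeta\perp\mathcal Y+D\mathcal Z+\operatorname{span}\{b,\,Ds,\,x\},\tag{3.3}$$
$$\xi^\top\zeta=0,\qquad(\xi^\top D^{-1}\xi)(\zeta^\top D\zeta)\ge4(x^\top s)^2.\tag{3.4}$$
*Then there exist $y,z$ with $y+Dz=b$ such that $\mathcal Y'=\mathcal Y+\mathbb Ry$ and $\mathcal Z'=\mathcal Z+\mathbb Rz$ satisfy*
$$\mathcal Y'\perp\mathcal Z',\qquad x+\xi\perp\mathcal Z',\qquad s+\zeta\perp\mathcal Y'.$$

**Proof.** Multiply $\mathcal Y,x,\xi,b,y$ by $D^{-1/2}$, and multiply $\mathcal Z,s,\zeta,z$ by $D^{1/2}$. This preserves the hypotheses and the conclusion, and reduces the proof to $D=I$. Now $\xi$ and $\zeta$ are orthogonal to each other and to $\mathcal Y,\mathcal Z,b,x,s$. Moreover, $\|\xi\|\|\zeta\|\ge2|x^\top s|$.

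Let $\mathcal U=(\mathcal Y+\mathcal Z)^\perp$, and let $\bar b,\bar x,\bar s$ be the projections of $b,x,s$ onto $\mathcal U$. Since $x\in\mathcal Y+\mathcal U$ and $s\in\mathcal Z+\mathcal U$, we have $\bar x^\top\bar s=x^\top s$. For all $\alpha,\beta\in\mathbb R$,
$$\|\alpha(\bar x+\xi)+\beta(\bar s+\zeta)\|^2-\|\alpha\bar x-\beta\bar s\|^2=4\alpha\beta\,x^\top s+\alpha^2\|\xi\|^2+\beta^2\|\zeta\|^2\ge0.$$
Hence
$$\alpha(\bar x+\xi)+\beta(\bar s+\zeta)\ \longmapsto\ \bar b^\top(\alpha\bar x-\beta\bar s)$$
is a well-defined linear functional of norm at most $\|\bar b\|$. Its domain is a subspace of $\mathcal U$ of dimension at most two. Represent the functional by a vector in that subspace. As $\dim\mathcal U\ge3$, we can add an orthogonal component to obtain $\eta\in\mathcal U$ with
$$\|\eta\|=\|\bar b\|,\qquad\eta^\top(\bar x+\xi)=\bar b^\top\bar x,\qquad\eta^\top(\bar s+\zeta)=-\bar b^\top\bar s.$$

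Write $b=b'+b''+\bar b$ with $b'\in\mathcal Y$ and $b''\in\mathcal Z$, and set
$$y=b'+\tfrac12(\bar b+\eta),\qquad z=b''+\tfrac12(\bar b-\eta).$$
Then $y+z=b$, $y\perp\mathcal Z$ and $z\perp\mathcal Y$. The three properties of $\eta$ give, in order, $y^\top z=0$, $z^\top(x+\xi)=0$ and $y^\top(s+\zeta)=0$. Finally, $x+\xi\perp\mathcal Z$ and $s+\zeta\perp\mathcal Y$ by hypothesis. $\square$

We apply Lemma 3.1 with $\xi$ consisting of $r$ spikes of height $h$, and $\zeta$ of one spike of height $M$. The parameters are restricted as follows.

**Assumption 2.** The positive integers $k,r$ and the real numbers $h,M$ satisfy
$$rh^2M^2\ge4n^2\quad\text{and}\quad500\,kN\le n,\qquad\text{where } N:=\max\{r,\ r|h|,\ |M|\}.$$

To control the accumulated corrections, we take orthogonal steps and freeze coordinates that have moved too far, as in discrepancy theory [14].

---

**Algorithm 1** (a resisting oracle for weighted projections)

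**Input:** $k,r,h,M$ and $K=\lceil16N\rceil$. Set $x=s=\mathbf 1$, $u=v=0$, $S=T=\emptyset$ and $\mathcal Y=\mathcal Z=\{0\}$. For each of the $k$ queries $(D,b)$, perform the following steps.

**Spike step:**

(1a) Call $i$ *free* if $i\notin S\cup T$, $|u_i|\le1/16$ and $|v_i|\le1/16$. Sort the free indices by $D_{ii}$. Split them into a lower part $J_-$ and an upper part $J_+$ whose sizes differ by at most one.

(1b) Let $\mathcal W_-$ be the subspace in (3.2) enlarged by $u$. Let $\mathcal W_+$ be the subspace in (3.3) enlarged by $v$.

(1c) Apply Lemma 2.2 to $(\mathcal W_-,J_-)$ with $r$ spikes, obtaining $(S',w)$. Apply it to $(\mathcal W_+,J_+)$ with one spike, obtaining $(T',w')$. Set
$$\xi=h(\mathbf 1_{S'}+w),\qquad\zeta=M(\mathbf 1_{T'}+w').$$

**Answer step:**

(2a) Return the pair $(y,z)$ given by Lemma 3.1, and replace $\mathcal Y,\mathcal Z$ by $\mathcal Y',\mathcal Z'$.

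(2b) Update $x\gets x+\xi$, $s\gets s+\zeta$, $u\gets u+hw$, $v\gets v+Mw'$, $S\gets S\cup S'$ and $T\gets T\cup T'$.

---

**Proposition 3.1.** *Under Assumption 2, Algorithm 1 is well defined. After $k$ queries we have $\mathcal Y\perp\mathcal Z$, $x\perp\mathcal Z$, $s\perp\mathcal Y$ and*
$$x=\mathbf 1+h\mathbf 1_S+u,\qquad s=\mathbf 1+M\mathbf 1_T+v,\tag{3.5}$$
*where $|S|=rk$, $|T|=k$ and $\|u\|_\infty,\|v\|_\infty\le1/8$.*

**Proof.** We show by induction that after $t$ queries these assertions hold with $t$ in place of $k$, and that
$$x^\top s=n,\qquad\|u\|^2\le tN/4,\qquad\|v\|^2\le tN/4.\tag{3.6}$$
This is clear for $t=0$. Suppose it holds for some $t<k$.

By (3.6), the number of indices that are not free is at most
$$t(r+1)+2\cdot256\cdot tN/4\le130\,kN.$$
Hence $J_-$ and $J_+$ each have at least $184\,kN$ elements. The subspaces $\mathcal W_\pm$ have dimension at most $2t+4\le4k$. Since $K\le17N$, Lemma 2.2 requires at most $8kK+r\le137\,kN$ indices. So step (1c) can be carried out.

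The vectors $\xi$ and $\zeta$ satisfy (3.2) and (3.3), and their supports are disjoint. Choose $\lambda>0$ with $D_{ii}\le\lambda$ on $J_-$ and $D_{ii}\ge\lambda$ on $J_+$. Then
$$(\xi^\top D^{-1}\xi)(\zeta^\top D\zeta)\ge\frac{rh^2}{\lambda}\cdot\lambda M^2\ge4n^2=4(x^\top s)^2.$$
Also $\dim\mathcal Y+\dim\mathcal Z\le2t\le n-3$. Lemma 3.1 therefore applies and preserves the three orthogonality relations. The identity $x^\top s=n$ is preserved because $\xi^\top s=x^\top\zeta=\xi^\top\zeta=0$.

The correction $hw$ is supported on free indices, and $\|hw\|_\infty\le N/K\le1/16$. Thus $\|u+hw\|_\infty\le1/8$. From $\mathbf 1_{S'}+w\perp u$ we obtain $|w^\top u|=|\mathbf 1_{S'}^\top u|\le r/16$, whence
$$\|u+hw\|^2\le\|u\|^2+\frac{r|h|}8+\frac{r^2h^2}K\le\|u\|^2+\frac N4.$$
The same argument with $(1,M)$ in place of $(r,h)$ applies to $v$. $\square$

## 4 Global complexity

### 4.1 Sign constraints and the Lasso

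We consider two choices of data:
$$g=\delta_{\mathbb R^n_+},\ \ c=-\mathbf 1;\qquad\text{or}\qquad g=\sqrt n\,\|\cdot\|_1,\ \ c=-(1+\sqrt n)\mathbf 1.\tag{4.1}$$

**Theorem 4.1.** *Let $(g,c)$ be either pair in (4.1), and suppose that*
$$k+1\le\min\Big\{\frac{\sqrt\kappa}{13},\ \frac{\sqrt n}{800}\Big\}.$$
*For every Newton-type method with $k$ monotone calls, there is a matrix $H$ with $I\preceq H\preceq\kappa I$ for which the output satisfies*
$$F(\widehat x)-F^*\ge\tfrac12\big(F(0)-F^*\big)>0.$$

**Proof.** Convert the calls into projection queries by Lemma 2.1, and append the query $(I,\widehat x)$. Answer these $m=k+1$ queries by Algorithm 1 with $r=1$ and $h=M=\sqrt{2n}$. Assumption 2 holds because $m\le\sqrt n/800$. By (3.5),
$$x,s\ge\tfrac78\mathbf 1,\qquad\|x\|^2,\|s\|^2\le\big(\tfrac98\sqrt n+\sqrt{2nm}\big)^2\le6.5\,nm.$$

Take $\mathcal L=\mathcal Z^\perp$ and $H=\Pi+\kappa(I-\Pi)$. By (3.1), this instance produces the given answers. Since $Hx=x$ and $x\ge0$,
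$$F^*\le\min_{t\ge0}F(tx)=-\frac{(\mathbf 1^\top x)^2}{2\|x\|^2}\le-\frac n{17m}.$$

Every entry of $\frac87s$ lies in $[1,\,1+2\sqrt n]$. Checking each coordinate shows that both pairs in (4.1) satisfy
$$c^\top\widehat x+g(\widehat x)\ge-\tfrac87s^\top\widehat x.$$
The last answer gives $\widehat x=y+z$ with $y\in\mathcal Y$ and $z\in\mathcal Z$. Hence $s^\top\widehat x=s^\top z$, and
$$F(\widehat x)\ge\frac\kappa2\|z\|^2-\frac87\|s\|\|z\|\ge-\frac{32\|s\|^2}{49\kappa}\ge-\frac{4.25\,nm}\kappa\ge-\frac n{34m}.$$
The last step uses $\kappa\ge169m^2$. Thus $F(\widehat x)\ge F^*/2$, which is the assertion because $F(0)=0$. $\square$

**Remark 4.1.** (i) Accelerated PG halves the gap with $O(\sqrt\kappa)$ products [5, Theorem 10.34]. Path following needs $O(\sqrt n)$ monotone calls, up to a logarithmic factor [16]. So both terms in the minimum are sharp.

(ii) Take $L=\kappa=169(k+1)^2$, and let $x^*$ be the minimizer. Since $F(0)-F^*\ge\|x^*\|^2/2$, we obtain
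$$F(\widehat x)-F^*\ge\frac{L\|x^*\|^2}{676(k+1)^2}.$$
Newton systems therefore do not improve the dimension-free convex rate $O(1/k^2)$.

### 4.2 Linear programming

After a diagonal scaling, every linear program with a known point on its central path takes the primal–dual form
$$\min\{\mathbf 1^\top x:\ x\in\mathbf 1+\mathcal L,\ x\ge0\},\qquad\max\{n-\mathbf 1^\top s:\ s\in\mathbf 1+\mathcal L^\perp,\ s\ge0\}.\tag{4.2}$$
A feasible pair has duality gap $x^\top s$. The central pair $(\mathbf 1,\mathbf 1)$ has gap $n$.

**Theorem 4.2.** *Let $1\le k\le\sqrt n/800$. No deterministic method with $k$ projection queries finds, for every $\mathcal L$, an interval of length $n/2$ containing the optimal value of (4.2). Consequently, the number of queries needed to find a feasible pair with gap at most $n/2$ is $\Theta(\sqrt n)$.*

**Proof.** Run Algorithm 1 with $r=1$ and $h=M=-\sqrt{2n}$. By (3.5) and $k\sqrt{2n}\le n/500$,
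$$x,s\le\tfrac98\mathbf 1,\qquad\mathbf 1^\top x,\ \mathbf 1^\top s\ge\big(\tfrac78-\tfrac1{500}\big)n>\tfrac98\cdot\tfrac34n.$$
For $\mathcal L=\mathcal Z^\perp$, the point $\mathbf 1-\frac89x$ is primal feasible, so the optimal value is below $n/4$. For $\mathcal L=\mathcal Y$, the point $\mathbf 1-\frac89s$ is dual feasible, so the optimal value is above $3n/4$. The method receives the same answers in both cases, and its interval cannot contain both values. A feasible pair with gap at most $n/2$ would supply such an interval.

For the upper bound, the short-step primal–dual method multiplies the gap by $1-0.4/\sqrt n$ in each iteration [24, Chapter 5]. Its step is one projection query with $D=\operatorname{diag}(x_i/s_i)$. $\square$

### 4.3 $\ell_p$ regression

For $p\in[1,\infty]$, consider
$$\min_{y\in\mathcal L}\|y-\mathbf 1\|_p,\tag{4.3}$$
and put $\chi(p)=|p-2|/(2p+|p-2|)$, with $\chi(\infty)=1/3$.

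**Theorem 4.3.** *Let $1\le k\le n^{\chi(p)}/12000$. No deterministic method with $k$ projection queries finds, for every $\mathcal L$, a feasible point of (4.3) whose value is at most twice the optimum.*

**Proof.** Let $p'$ be the conjugate exponent and let $\nu=\min\{p,p'\}\in[1,2]$. Then $\chi(p)=(2-\nu)/(2+\nu)$, so
$$\tau:=\frac n{500k}\ge24\,n^{2\nu/(2+\nu)}.$$
Choose $r=\lfloor\tau\rfloor$, $h=1/8$ and $M=\tau^{1/\nu}$. Assumption 2 holds, since $N\le\tau$ and
$$rh^2M^2\ge\tau^{1+2/\nu}/128\ge4n^2.$$
Proposition 3.1 gives
$$\|x-\mathbf 1\|_\infty\le\tfrac14,\qquad\|s-\mathbf 1\|_\nu\le\big(\tfrac18+500^{-1/\nu}\big)n^{1/\nu}\le\tfrac14n^{1/\nu}.$$

If $p<2$, we pass $(D^{-1},D^{-1}b)$ to Algorithm 1 in place of $(D,b)$ and swap the two components of each answer. This interchanges $\mathcal Y$ with $\mathcal Z$, and $x$ with $s$. For every $p$ we thus obtain $x\perp\mathcal Z$ and $s\perp\mathcal Y$ with
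$$\|x-\mathbf 1\|_p\le\tfrac14n^{1/p},\qquad\|s-\mathbf 1\|_{p'}\le\tfrac14n^{1/p'}.$$

The output $y$ must be feasible for $\mathcal L=\mathcal Y$, so $y\perp s$. By Hölder's inequality,
$$\|y-\mathbf 1\|_p\ge\frac{\mathbf 1^\top s}{\|s\|_{p'}}\ge\frac{3n/4}{5n^{1/p'}/4}=\frac35n^{1/p}.$$
For $\mathcal L=\mathcal Z^\perp$ the output is the same, while the optimum is at most $n^{1/p}/4$. $\square$

The exponent $\chi(p)$ is attained by the methods of [1] for $1<p<\infty$, and by those of [7, 10] for $p\in\{1,\infty\}$.

## 5 Convergence rates in high dimension

We now allow all queries of Definition 2.1, including indefinite and singular ones. The hard instances are chains, as in [6, 19]. A linear solve would pass through an ordinary chain at once. We therefore build links that communicate through the sign constraints.

Fix positive integers $m,K$ with $n\ge10m^2K$. Partition $[n]$ into $I_0=\{i_0\}$ and layers $I_1,\dots,I_m$, each of size at least $3(2mK+1)$. A *chain* consists of $o_0=\mathbf e_{i_0}$ and the vectors
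$$a_t=(\mathbf e_{i_t}+u_t)-(\mathbf e_{j_t}+v_t),\qquad o_t=(\mathbf e_{i_t}+u_t)+\beta_t(\mathbf e_{j_t}+v_t),\qquad t\in[m].\tag{5.1}$$
Here $i_t,j_t\in I_t$ are distinct and $\beta_t\in[0,1]$. The vectors $u_t,v_t$ have disjoint supports in $I_t\setminus\{i_t,j_t\}$ and satisfy
$$\|u_t\|_\infty,\ \|v_t\|_\infty,\ \|u_t\|^2,\ \|v_t\|^2\le1/K.$$
Given $\theta\in\mathbb R$ and a symmetric $2\times2$ matrix $E$, define
$$H_t=\theta I+\sum_{l=1}^t\,[\,o_{l-1}\ \ a_l\,]\,E\,[\,o_{l-1}\ \ a_l\,]^\top.$$

**Lemma 5.1.** *Fix $\theta$, $E$ and a Newton-type method with $k\le m-2$ calls. There exist a chain and valid oracle answers for $H=H_m$ such that the output satisfies $a_t^\top\widehat x=0$ for all $t\ge k+2$.*

**Proof.** Append copies of the query $(0,I,\widehat x)$ until there are $m$ queries. We construct layer $t$ after seeing the $t$th query $(A,B,b)$. Let $d^1,\dots,d^{t-1}$ be the earlier answers, and put $\pi_i=\theta A_{ii}+B_{ii}$ for $i\in I_t$.

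Define a vector $w$ and a diagonal matrix $G$, both supported in $I_t$, as follows. If all $\pi_i$ are nonzero, let $w_i=b_i/\pi_i$ and $G_{ii}=A_{ii}/\pi_i$. If some $\pi_i$ vanishes, let $w=\mathbf e_i$ for one such $i$, and let $G=0$.

Apply Lemma 2.2 with $r=1$ to $\operatorname{span}\{d^1,\dots,d^{t-1},w\}$ on three disjoint parts of $I_t$. Among the three resulting vectors there are two, $\eta_1$ and $\eta_2$, for which $\eta_1^\top G\eta_1$ and $\eta_2^\top G\eta_2$ are both nonnegative or both negative. Order them so that
$$\eta_1^\top G\eta_1=\beta_t\,\eta_2^\top G\eta_2\quad\text{for some }\beta_t\in[0,1].$$
Set $a_t=\eta_1-\eta_2$ and $o_t=\eta_1+\beta_t\eta_2$. These vectors have the form (5.1). Since $\eta_1$ and $\eta_2$ have disjoint supports, $o_t^\top Ga_t=0$.

Suppose that all $\pi_i$ are nonzero. Let $d^t$ be any valid answer for $H_t$, so that $(AH_t+B)d^t=\sigma b$ with $\sigma\in\{0,1\}$. On $I_t$, the vector $H_td^t$ equals $\theta d^t+\lambda a_t$ for a scalar $\lambda$. Hence $d^t=\sigma w-\lambda Ga_t$ on $I_t$, which gives $o_t\perp d^t$.

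Suppose instead that some $\pi_i$ vanishes, and return $d^t=w=\mathbf e_i$. Since $a_t\perp w$, we have $H_tw=\theta w$. So $w$ is a null vector of $AH_t+B$, and again $o_t\perp d^t$.

For $l>t$, both $o_{l-1}$ and $a_l$ are orthogonal to $d^t$. Therefore $H_md^t=H_td^t$, and every answer is valid for $H_m$. Finally, $d^{k+1}=\widehat x$ is orthogonal to $a_t$ for $t\ge k+2$. $\square$

### 5.1 Strongly convex problems

**Theorem 5.1.** *Let $\kappa>25$, $k\ge1$, $n\ge600k^2\sqrt\kappa$ and $g=\delta_{\mathbb R^n_+}$. For every Newton-type method with $k$ calls, there are an instance of (1.1) and valid oracle answers with the following properties. The matrix $H$ is positive definite with condition number at most $\kappa$, the minimizer $x^*\neq0$ is strictly complementary, and*
$$\|\widehat x-x^*\|\ge\frac13\Big(1-\frac5{\sqrt\kappa}\Big)^{k+2}\|x^*\|.$$

**Proof.** Put $\rho=1-5/\sqrt\kappa$, $\theta=(1-\rho)^2/2$, $m=2k+3$ and $K=\lceil2\sqrt\kappa\rceil$. Then $n\ge10m^2K$ and $1/K\le(1-\rho)/10$. Let $\phi_t=(1-\rho)\rho^{t-1}$ for $t\in[m]$, and let $\phi_0=\phi_{m+1}=0$. On $I_t$, let $c$ have the constant value
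$$c^{(t)}=\phi_t-\phi_{t+1}-\theta\rho^t.$$
Thus $c$ does not depend on the chain. Apply Lemma 5.1 with $E=\begin{pmatrix}1&-1\\-1&1\end{pmatrix}$, so that
$$x^\top Hx=\theta\|x\|^2+\sum_{t=1}^m(o_{t-1}^\top x-a_t^\top x)^2.$$
The layers are disjoint and $\|a_t\|^2,\|o_t\|^2\le2.2$. Hence $\theta I\preceq H\preceq(\theta+8.8)I\preceq\kappa\theta I$.

We claim that $x^*=\sum_{t=0}^m\rho^t\mathbf e_{i_t}$. Since $o_{t-1}^\top x^*-a_t^\top x^*=\phi_t$,
$$\nabla f(x^*)=\theta x^*+c+\sum_{t=1}^m\phi_t(o_{t-1}-a_t).$$
This vanishes at each $i_t$ by the choice of $c$. For $t\in[m]$ we have $c^{(t)}\ge(1-\rho)\phi_t/2$. The entry at $j_t$ is $c^{(t)}+\phi_t+\beta_t\phi_{t+1}>0$. Every other entry in $I_t$ is at least $c^{(t)}-2\phi_t/K>0$. So $x^*$ is the minimizer, and it is strictly complementary.

Since the $a_t$ are mutually orthogonal, Lemma 5.1 gives
$$\|\widehat x-x^*\|^2\ge\sum_{t=k+2}^{2k+3}\frac{(a_t^\top x^*)^2}{\|a_t\|^2}\ge\frac{\rho^{2k+4}}{2.2}\sum_{t=0}^{k+1}\rho^{2t}\ge\frac{\rho^{2k+4}}{4.4}\|x^*\|^2.\qquad\square$$

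**Remark 5.1.** On these instances $\mathcal R_\gamma$ is affine near $x^*$ with a nonsingular Jacobian. The local regularity conditions of [20, 25] therefore hold. Nevertheless, the number of steps before superlinear convergence begins cannot be bounded in terms of $\kappa$ alone, whatever globalization is used within Definition 2.1.

### 5.2 Nonconvex problems

Suppose that $F(0)-F^*\le\Delta$. By the descent inequality, PG with $\gamma=1/(2L)$ finds a point with $\|\mathcal R_\gamma(x)\|\le\sqrt{8L\Delta/k}$ within $k$ steps. This is optimal up to a constant.

**Theorem 5.2.** *Let $L,\Delta>0$, $k\ge1$ and $n\ge8000(k+2)^2$. For every Newton-type method with $k$ calls, there are an instance of (1.1) and valid oracle answers such that $g$ is the indicator of a box, $\|H\|_2\le L$, $F(0)-F^*\le\Delta$, and*
$$\|\mathcal R_\gamma(\widehat x)\|\ge\frac1{2000}\sqrt{\frac{L\Delta}k}\qquad\text{for all }\gamma\in(0,1/L].$$

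**Proof.** By scaling $x$ and $F$, we may assume that $L=14$ and $\Delta=100k$. For convex $g$, the norm $\|\mathcal R_\gamma(x)\|$ is nonincreasing in $\gamma$ [5, Theorem 10.9]. It therefore suffices to show that $\|\mathcal R_1(\widehat x)\|>1/50$.

Let $g=\delta_{[0,1]^n}$, let $c_{i_0}=-2$, and let $c_i=1$ for $i\ne i_0$. Apply Lemma 5.1 with $m=k+2$, $K=800$, $\theta=1$ and $E=\begin{pmatrix}0&-3\\-3&0\end{pmatrix}$. Writing $\alpha_t=a_t^\top x$, $\omega_t=o_t^\top x$ and $\alpha_{m+1}=0$, we have
$$f(x)=\tfrac12\|x\|^2+c^\top x-3\sum_{t=1}^m\omega_{t-1}\alpha_t.$$
On $I_t'=I_t\setminus\{i_t,j_t\}$, both $a_t$ and $o_t$ have norm at most $\delta=1/20$.

**Step 1: the instance is admissible.** First, $\|H\|_2\le1+6(2+\delta^2)\le14$. For $x\in[0,1]^n$, both $|\alpha_t|$ and $|\omega_t|$ are at most $2+\delta\|x_{I_t}\|$. Hence
$$\sum_t\omega_{t-1}\alpha_t\le8(m+1)+2\delta^2\|x\|^2.$$
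It follows that $F(x)\ge-2-24(m+1)\ge-100k$, while $F(0)=0$.

**Step 2: the corrections are inactive.** Let $x=\widehat x$, and let $z$ be the projection of $x-\nabla f(x)$ onto $[0,1]^n$. Suppose that $\varepsilon:=\|x-z\|=\|\mathcal R_1(x)\|\le1/50$. On $I_t$ with $t\ge1$,
$$x-\nabla f(x)=-\mathbf 1+3(\omega_{t-1}a_t+\alpha_{t+1}o_t).\tag{5.2}$$
Let $\Lambda$ be the largest of all $|\alpha_t|$ and $|\omega_t|$. By (5.2), $\|z_{I_t'}\|\le6\delta\Lambda$. Thus $\Lambda\le2+6\delta^2\Lambda+2\varepsilon$, which gives $\Lambda\le3$. Now $6\delta\Lambda<1$, so (5.2) yields $z_{I_t'}=0$. Consequently,
$$\alpha_t\ge z_{i_t}-z_{j_t}-2\varepsilon\quad(t\ge1),\qquad\omega_t\ge z_{i_t}-2\varepsilon\ge-2\varepsilon\quad(t\ge0).\tag{5.3}$$

**Step 3: every layer is switched on.** By (5.2), $z_{i_t}$ and $z_{j_t}$ are the projections onto $[0,1]$ of
$$p_t=-1+3(\omega_{t-1}+\alpha_{t+1})\quad\text{and}\quad q_t=-1+3(-\omega_{t-1}+\beta_t\alpha_{t+1}).$$
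If $z_{j_t}>0$, then $q_t>0$, which forces $\alpha_{t+1}>0$. In that case $p_t-q_t\ge6\omega_{t-1}\ge-12\varepsilon$. The projection is monotone and nonexpansive, so $z_{i_t}-z_{j_t}\ge-12\varepsilon$. This inequality also holds if $z_{j_t}=0$. By (5.3), $\alpha_t\ge-14\varepsilon$ for all $t$.

The entry $z_{i_0}$ is the projection of $2+3\alpha_1\ge1$, so it equals $1$. If $z_{i_{t-1}}=1$, then $p_t\ge2-48\varepsilon>1$, so $z_{i_t}=1$. By induction, $z_{i_m}=1$. Also $q_m=-1-3\omega_{m-1}<0$, so $z_{j_m}=0$. Now (5.3) gives $a_m^\top\widehat x\ge1-2\varepsilon>0$, which contradicts Lemma 5.1. $\square$

## 6 Conclusions

For deterministic methods, exact Newton systems do not improve the dimension-free worst-case rates of composite optimization, even when the smooth term is quadratic. When dependence on the dimension is allowed, the exponent $1/2$ of interior-point methods and the exponents $\chi(p)$ of $\ell_p$ regression are optimal.

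These are oracle bounds, and they do not restrict methods that inspect the entries of the matrix. Two questions remain open. The first is the complexity of randomized methods, which our resisting oracles do not address. The second is whether the full bound $O(\sqrt n\log(1/\epsilon))$ is optimal, since Theorem 4.2 treats a constant-factor reduction of the gap.
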